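# The metric of a quotient determines its smooth functions and its basic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isometry between orbit spaces of proper isometric actions is a diffeomorphism, and that every diffeomorphism between such spaces preserves the basic differential forms. The same holds for leaf spaces of singular Riemannian foliations with closed leaves, and more generally for bases of manifold submetries. This answers four questions of Alexandrino and Lytchak. In particular, orthogonal representations of compact groups with isometric orbit spaces have isomorphic rings of invariants. The proof uses the basic mean curvature and Álvarez López's projection onto basic functions.

## 1. Introduction

Let $M$ be a complete connected smooth Riemannian manifold. A *manifold submetry* is a map $\sigma:M\to X$ onto a metric space that sends each closed ball onto the closed ball of the same radius about the image of its centre, and whose fibres are smooth embedded submanifolds. A fibre may be disconnected, but its components must have the same dimension. Examples are the quotient maps of closed groups of isometries and of singular Riemannian foliations with closed leaves.

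A function on $M$ is *basic* if it is constant on the fibres. A function $F$ on an open set $U\subset X$ is *smooth* if $F\circ\sigma$ is smooth. A *diffeomorphism* between two bases is a homeomorphism that identifies their sheaves of smooth functions.

The points of $X$ with Euclidean tangent cone form an open dense manifold $X_{\rm reg}$. A *basic form* on $U$ is a form on $U\cap X_{\rm reg}$ whose pullback extends smoothly to $\sigma^{-1}(U)$.

Smooth functions and basic forms are defined using $M$. Motivated by the Myers–Steenrod theorem, Alexandrino and Lytchak [AL] asked whether they depend only on $X$:

- **Question 1.1.** Is every isometry between orbit spaces a diffeomorphism?
- **Question 2.1.** Does every diffeomorphism between orbit spaces preserve basic forms?
- **Questions 2.2 and 3.3.** Does every isometry between orbit spaces, or between leaf spaces of closed singular Riemannian foliations, preserve basic forms?

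### Previous results

The restriction theorems of Chevalley and Luna–Richardson treat particular isometries; see [AL]. The best general results I know are the following.

- Alexandrino and Lytchak [AL] answered all four questions for quotients that are Riemannian orbifolds. They also answered Question 1.1 in dimension at most three.
- Alexandrino and Radeschi [AR1] proved that an isometry of leaf spaces is smooth if it preserves the codimension of the leaves, or if the leaf spaces have no boundary. For arbitrary isometries they obtained $C^1$ regularity. Flows of isometries are treated in [AR2].
- Mendes and Radeschi [MR3, Theorem F] proved that the leaf space of a foliation of a round sphere determines the basic polynomials of degree two.

### New results

**Main Theorem.** *Let $M\to X$ and $M'\to X'$ be manifold submetries. Every isometry $X\to X'$ is a diffeomorphism. Every diffeomorphism $X\to X'$ induces an isomorphism of the sheaves of basic forms.*

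So all four questions have affirmative answers, with no assumption on dimension, boundary or codimension of fibres. The theorem follows from three intrinsic descriptions.

The projections of the geodesics $\mathbb R\to M$ orthogonal to the fibres are called *quotient geodesics*. They are known to depend only on the metric space $X$; see (F2) below. A *geodesic polynomial of degree at most $d$* is a continuous function whose restriction to every quotient geodesic is a polynomial of degree at most $d$.

Call a manifold submetry $\sigma:V\to C$ *conical* if $V$ is a Euclidean vector space, $C$ is a metric cone, and $\sigma$ preserves norms and commutes with positive dilations.

**Theorem A.** *Let $\sigma:V\to C$ be conical and let $F:C\to\mathbb R$. Then $F\circ\sigma$ is a polynomial of degree at most $d$ if and only if $F$ is a geodesic polynomial of degree at most $d$.*

**Corollary.** *For orthogonal representations of compact groups, every isometry $V/G\to V'/G'$ induces a degree-preserving isomorphism $\mathbb R[V']^{G'}\to\mathbb R[V]^G$.*

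**Theorem B.** *Let $X$ be the base of a manifold submetry. A function $F$ is smooth near $x\in X$ if and only if, near the vertex of $T_xX$,*
$$F\circ\exp_x=g(\rho_1,\dots,\rho_l)$$
*for some $g\in C^\infty(\mathbb R^l)$ and some geodesic polynomials $\rho_i$ on $T_xX$.*

By a *tensor field on $U\subset X$* we mean a smooth tensor field on an open dense subset of $U\cap X_{\rm reg}$. We identify fields or functions that agree on an open dense set. A $k$-vector field $\Xi$ on $U$ is a *$k$-derivation* if $\Xi(dF_1\wedge\dots\wedge dF_k)$ is smooth on $U'$ whenever $F_1,\dots,F_k$ are smooth on an open set $U'\subset U$.

**Theorem C.** *A $k$-form $\omega$ on $U$ is basic if and only if $\omega(\Xi)$ is smooth for every $k$-derivation $\Xi$ on an open subset of $U$.*

The criterion in Theorem B is preserved by isometries. A diffeomorphism restricts to an ordinary diffeomorphism between open dense subsets of the regular parts, so it preserves the criterion in Theorem C. Thus Theorems B and C imply the Main Theorem.

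### Method

For a regular Riemannian foliation, Álvarez López [Álv] constructs the orthogonal projection onto basic forms by averaging. This projection is $C^\infty$-continuous, positive, and linear over basic functions. He shows that the basic codifferential differs from the transverse one only by the basic component of the mean curvature, and that changing the metric changes this component by an exact form. Averaging was developed further in [PR] and carried to singular foliations of spheres in [LR].

Two conical submetries with the same base are in the same situation. Their mean curvature forms are basic and differ by the differential of the logarithm of the ratio of fibre volumes. The elliptic bootstrap of [AR1] needs this difference to vanish, but in general it is singular. For example, the Laplacian on $\mathbb R^n/O(n)=[0,\infty)$ is $F''+(n-1)F'/r$.

We do not compare the two Laplacians. We show instead that each of them preserves the geodesic polynomials. The positivity and linearity of the basic projection then take us from polynomials to smooth functions and forms.

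The suggestion to recognize invariants by their behaviour along geodesics is from [AL, §1.2]. For group actions, polynomial basic forms were related to double duals of Kähler differentials by Brion [Br].

## 2. Preliminaries

Write $L_p$ for the fibre through $p$ and $\nu_p$ for its normal space at $p$. Vectors in $\nu_p$ are *horizontal*. A union of fibres is *saturated*. Put $R=\sigma^{-1}(X_{\rm reg})$, and call its points and fibres *regular*.

We use the following known facts.

**(F1)** The space $X$ has curvature locally bounded below. For $p\in L=\sigma^{-1}(x)$, the differential of $\sigma$ restricts to a conical manifold submetry $\sigma_p:\nu_p\to T_xX$ [MR2, §3.2]. These maps together define $\hat\sigma:\nu L\to T_xX$.

**(F2)** A geodesic that is horizontal at one time is horizontal at all times. If $\sigma(p)=\sigma(q)$ and $\sigma_pv=\sigma_qw$, then $\sigma(\exp tv)=\sigma(\exp tw)$ for all $t\in\mathbb R$. The resulting family of curves in $X$ depends only on the metric of $X$. See [MR2, §§3.3–3.4], and [LT] for foliations.

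**(F3)** For each fibre $L=\sigma^{-1}(x)$ there is $\varepsilon>0$ with the following properties.

- The normal exponential map is a diffeomorphism from the vectors of length less than $\varepsilon$ onto the $\varepsilon$-tube about $L$.
- The metric exponential map $\exp_x$ is a homeomorphism between the $\varepsilon$-balls in $T_xX$ and $X$, and $\sigma\circ\exp=\exp_x\circ\,\hat\sigma$.
- Near each point of $L$, the foot-point projection $\pi$ onto $L$ restricts to a submersion on every fibre.

See [KL, Theorem 1.3], [MR2, Appendix B] and [Ly, Theorem 5.2].

**(F4)** The set $X_{\rm reg}$ is open and dense [KL, Theorem 1.6]. A horizontal geodesic that meets $R$ lies in $R$ except at a discrete set of times [Ly, Corollary 1.4].

By (F3), functions of the squared distance to a fibre give smooth basic cutoff functions. Since fibres are equidistant, a continuous function that is basic on a dense saturated set is basic everywhere.

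**Lemma 2.1.** *Let $L=\sigma^{-1}(x)$ and $\rho:T_xX\to\mathbb R$. If $\rho\circ\sigma_q$ is a polynomial of degree at most $d$ for every $q\in L$, then $\rho\circ\hat\sigma$ is smooth on $\nu L$.*

*Proof.* Fix $p\in L$. Choose short vectors $v_1,\dots,v_N\in\nu_p$ such that evaluation at them is an isomorphism from the polynomials of degree at most $d$ onto $\mathbb R^N$.

By (F3), there are smooth local sections $s_i$ of $\nu L$ with $s_i(p)=v_i$ such that $\exp s_i$ stays in one fibre. Since $\exp_x$ is injective, $\hat\sigma\circ s_i$ is constant. So $\rho\circ\sigma_q$ takes fixed values at the points $s_i(q)$. By Cramer's rule, its coefficients are smooth in $q$ near $p$. ∎

**Lemma 2.2.** *For $x\in X_{\rm reg}$ and $p\in\sigma^{-1}(x)$, the map $\sigma_p$ is a linear isometry, and $\hat\sigma$ is smooth. The map $\sigma:R\to X_{\rm reg}$ is a smooth Riemannian submersion.*

*Proof.* Suppose $\sigma_pv=a$, and fix $u$ with $\sigma_pu=-a$. Then $|u-v|\ge2|a|=|u|+|v|$, so $v=-u$. Thus $\sigma_p$ is an injective submetry fixing $0$, and hence a linear isometry.

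Lemma 2.1 shows that $\hat\sigma$ is smooth. By (F3), the maps $\exp_x^{-1}$ are charts in which $\sigma$ is a smooth submersion. Local sections of $\sigma$ show that these charts are compatible. The inner products on the spaces $\nu_p$ along a fibre all push forward to the same inner product, which is smooth by the same local sections. ∎

## 3. The mean curvature

In Sections 3–5, $\sigma:V\to C$ is conical, $n=\dim V$ and $m=\dim C$. The fibres lie in spheres about $0$, so they are compact. Every line through $0$ is horizontal.

Let $S_ve=-(D_ev)^\top$ be the shape operator of a fibre, and let $\kappa(v)=\operatorname{tr}S_v$ be its mean curvature form.

Fix a regular fibre $L=\sigma^{-1}(x)$ and $a\in T_xC$. For $p\in L$ put
$$\xi(p)=\sigma_p^{-1}(a),\qquad \varphi_t(p)=p+t\xi(p).$$
By (F2), $\varphi_t(L)$ lies in one fibre $L_t$. Call $t$ regular if $L_t$ is regular. The next lemma is essentially known [AR1, LR, MR2]; we prove the form we need.

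**Lemma 3.1.** *For regular $t$, the map $\varphi_t:L\to L_t$ is a diffeomorphism with constant Jacobian. The function $\kappa(\xi)$ is constant on $L$.*

*Proof.* For regular $t$, the velocities $\xi(p)$ at the points $\varphi_t(p)$ all project to one vector $a'$. By (F2), the same construction for $L_t$ and $-a'$ gives a smooth inverse of $\varphi_t$.

Let $j_p(t)\ge0$ be the Jacobian of $\varphi_t:L\to V$ at $p$. Put $D_p(t)=\det(I-tS_{\xi(p)})$. The map
$$\Phi:L\times T_xC\to V,\qquad \Phi(p,b)=p+\sigma_p^{-1}(b),$$
has Jacobian $|D_p(t)|$ at $(p,ta)$. Also, $\psi(b)=\sigma\Phi(p,b)$ is independent of $p$. For regular $t$, splitting the target into vertical and horizontal parts gives $|D_p(t)|=j_p(t)\,|\det d\psi_{ta}|$. By (F4) and continuity,
$$|D_p(t)|\,j_q(t)=|D_q(t)|\,j_p(t)\qquad(p,q\in L,\ t\in\mathbb R).\tag{1}$$

Fix $t_0\ne0$. For regular $t$ close to $t_0$ we have $\varphi_{t_0}=\pi\circ\varphi_t$, where $\pi$ is the foot-point projection onto $L_{t_0}$. By (F3), the kernel of $(d\varphi_{t_0})_p$ has dimension $r=\dim L-\dim L_{t_0}$, independent of $p$.

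If $e$ is in this kernel, then $d\varphi_t(e)=(1-t/t_0)e$. The symmetry of the shape operator gives
$$\langle e,d\varphi_{t_0}e'\rangle=\langle d\varphi_{t_0}e,e'\rangle=0\qquad(e'\in T_pL),$$
so the kernel is orthogonal to the image. Hence $j_p(t)$ equals $|1-t/t_0|^r$ times a function that is continuous and positive near $t_0$.

By (1), $D_p$ and $D_q$ have the same real roots with the same multiplicities. All their roots are real, and $D_p(0)=D_q(0)=1$. Thus $D_p=D_q$, and then $j_p=j_q$. Finally, $\kappa(\xi(p))=-D_p'(0)$. ∎

For a smooth basic function $f=F\circ\sigma$ on $R$, we have
$$\Delta f=(\Delta_{C_{\rm reg}}F)\circ\sigma-\kappa(\nabla f).\tag{2}$$
By Lemma 3.1, $\Delta f$ is basic. The function $|\nabla f|^2$ is basic too.

## 4. Functions that are polynomial along horizontal lines

Call an open dense saturated set $W\subset R$ *admissible* if every horizontal line meeting $W$ lies in $W$ except at a discrete set of times. The set $R$ is admissible. So is $R\cap\{a\ne0\}$ for any nonzero basic polynomial $a$.

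Fix an admissible $W$. A *$W$-line* is a curve $\gamma(t)=p+tv$, with $v\in\nu_p$, that meets $W$. We allow $v=0$, and we allow $p\notin W$.

Let $\mathcal Q_d$ be the space of smooth functions on $W$, not necessarily basic, that agree along each $W$-line with a polynomial of degree at most $d$. Then $\mathcal Q=\bigcup_d\mathcal Q_d$ is an algebra.

**Theorem 4.1.** *Every basic $f\in\mathcal Q_d$ is the restriction of a basic polynomial of degree at most $d$.*

Let $u\in\mathcal Q_d$ and let $L$ be any fibre. The pairs $(p,v)\in\nu L$ that define $W$-lines form an open set. On this set write
$$u(p+tv)=\sum_{j=0}^dc_j(p,v)\,t^j\qquad\text{whenever }p+tv\in W.\tag{3}$$
The $c_j$ are smooth. Indeed, near a given pair they are found by Lagrange interpolation at $d+1$ fixed times at which the line lies in $W$.

Fix a fibre $L_0\subset W$, and define $E:\nu L_0\to V$ by $E(p,v)=p+v$. This map is proper and surjective.

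**Lemma 4.2.** *Every $u\in\mathcal Q$ is bounded on bounded sets. For each $r$, the first two derivatives of the polynomials $u\circ\gamma$ are bounded on $[-r,r]$, uniformly over all $W$-lines with $|\gamma(0)|,|\gamma'(0)|\le r$.*

*Proof.* For $L=L_0$, the $c_j$ are defined on all of $\nu L_0$, and $u\circ E=\sum c_j$ on $E^{-1}(W)$. This gives the first assertion. The second follows because all norms on polynomials of bounded degree are equivalent. ∎

The next lemma is the central step.

**Lemma 4.3.** *If $u\in\mathcal Q_d$ extends continuously to $V$, then its partial derivatives belong to $\mathcal Q_d$.*

*Proof.* Let $\gamma(t)=p+tv$ be a $W$-line, and use (3) for $L=L_p$. By continuity, $c_0(q,w)=u(q)$, which is independent of $w$.

For $h\in\nu_p$, differentiate (3) along $s\mapsto(p,v+sh)$. This shows that $t\,du_{\gamma(t)}(h)$ is a polynomial of degree at most $d$ with zero constant term. So $du_{\gamma(t)}(h)$ is a polynomial.

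Next let $e\in T_pL$ satisfy $S_ve=\lambda e$. Take a curve $p(s)$ in $L$ with $p'(0)=e$, and extend $v$ to a field $v(s)$ that is parallel for the normal connection. Then $v'(0)=-\lambda e$. Differentiating (3) shows that $(1-\lambda t)\,du_{\gamma(t)}(e)$ is a polynomial of degree at most $d$.

The operator $S_v$ is symmetric, so these vectors $h$ and $e$ span $V$, and the numbers $\lambda$ are real. Therefore each component of $\nabla u(\gamma(t))$ is a rational function of $t$ with three properties: it is $O(|t|^d)$ at infinity, all its poles are real, and $0$ is not a pole.

By (F2), any point of $\gamma$ can serve as $p$. Hence there are no poles at all. ∎

**Lemma 4.4.** *There is a closed null set $Z\subset V$ with the following property. If $u\in\mathcal Q$ extends continuously to $V$, then the extension is smooth on $V\setminus Z$, and its classical first derivatives there are its distributional derivatives on $V$.*

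*Proof.* Let $Z$ be the set of critical values of $E$. It is closed because $E$ is proper. It consists of the points $p+v/\lambda$, where $v$ is a unit normal to $L_0$ at $p$ and $\lambda\ne0$ is an eigenvalue of $S_v$.

The ordered eigenvalues are Lipschitz functions on the unit normal bundle, which is compact of dimension $n-1$. For points of $Z$ in a bounded region, $|\lambda|$ is bounded below. Hence $Z$ has locally finite $(n-1)$-dimensional Hausdorff measure. By Eilenberg's inequality [Fe, 2.10.25], almost every line parallel to a coordinate axis meets $Z$ in a locally finite set.

By continuity along lines, $u\circ E=\sum c_j$ on all of $\nu L_0$. So $u$ is smooth on $V\setminus Z$. Its gradient there is bounded on bounded sets, by Lemmas 4.3 and 4.2 and the density of $W$. Thus $u$ is locally absolutely continuous on almost every line parallel to an axis. Integration by parts along these lines proves the claim. ∎

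**Lemma 4.5.** *If $f\in\mathcal Q$ is basic, then $f$ and $\nabla f$ extend continuously to $V$.*

*Proof.* For $x,y\in W$, let $y'$ be a point of $L_y$ nearest to $x$. The segment from $y'$ to $x$ lies on a $W$-line and has length at most $|x-y|$. Also $f(y')=f(y)$. By Lemma 4.2, $f$ is Lipschitz on bounded sets, so it extends continuously.

By Lemma 4.3, the basic function $|\nabla f|^2$ belongs to $\mathcal Q$. By the previous paragraph, $|\nabla f|$ extends to a continuous function $\mu$ on $V$. Integrating along the same segments, and using density, we get
$$|f(x)-f(y)|\le|x-y|\sup_{|z-p|\le3r}\mu(z)\qquad\text{if }|x-p|,|y-p|<r.\tag{4}$$

Fix $p\in V$. Let $w$ be a limit of vectors $\nabla f(x_i)$, where $x_i\in W$ and $x_i\to p$. Then $|w|=\mu(p)$. These gradients are horizontal, so Lemma 4.2 gives
$$f(x_i+t\nabla f(x_i))=f(x_i)+t\mu(x_i)^2+O(t^2)$$
uniformly in $i$. Hence $f(p+tw)=f(p)+t\mu(p)^2+O(t^2)$ for both signs of $t$.

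If $w'$ is another such limit, then (4) gives, as $t\downarrow0$,
$$2t\mu(p)^2+O(t^2)=f(p+tw)-f(p-tw')\le t\,|w+w'|\,(\mu(p)+o(1)).$$
If $\mu(p)>0$, then $|w+w'|\ge|w|+|w'|$, so $w=w'$. If $\mu(p)=0$, both vectors vanish. Thus $\nabla f$ has a limit at every point of $V$, and so it extends continuously. ∎

The last step adapts a classical differentiability argument for Lipschitz functions [Fi].

*Proof of Theorem 4.1.* By Lemmas 4.5 and 4.3, the first derivatives of $f$ belong to $\mathcal Q$ and extend continuously. By Lemma 4.3 again, $\Delta f\in\mathcal Q$. By (2), $\Delta f$ is basic, so it too extends continuously.

Apply Lemma 4.4 to $f$ and to its first derivatives. The distributional Laplacian of $f$ equals its classical Laplacian on $V\setminus Z$. By density of $W$, this is the continuous extension of $\Delta f$.

We may now repeat the argument with $\Delta f$ in place of $f$. Thus all the distributions $\Delta^jf$ are continuous functions. By elliptic regularity, $f$ is smooth on $V$.

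On each line through $0$ and a point of $W$, the function $f$ is a polynomial of degree at most $d$. So it equals its Taylor polynomial of degree $d$ at $0$, first on $W$ and then everywhere. It is basic by continuity. ∎

*Proof of Theorem A.* Quotient geodesics are the projections of horizontal lines, so the condition is necessary.

Conversely, let $F$ be a geodesic polynomial of degree at most $d$. For $x\in C_{\rm reg}$ and small $a\in T_xC$, the vanishing of the $(d+1)$-st finite difference gives
$$F(x)=\sum_{j=1}^{d+1}(-1)^{j+1}\binom{d+1}{j}F(\exp_x(ja)).$$
Integrate in $a$ against a smooth radial bump function with small support and integral one. In the $j$-th term substitute $y=\exp_x(ja)$. Locally in $x$, each term becomes the integral of $F(y)$ against a smooth kernel. So $F$ is smooth on $C_{\rm reg}$.

Now apply Theorem 4.1 to $F\circ\sigma$ with $W=R$, and use continuity. ∎

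## 5. The basic projection

Let $B=\mathbb R[V]$. Let $A\subset B$ be the algebra of basic polynomials, and let $\mathcal O\subset C^\infty(V)$ be the algebra of smooth basic functions. We also regard their elements as functions on $C$. By Theorem A, $A$ is the algebra of geodesic polynomials.

Following [Álv, (2.6)], define
$$\Pi u(p)=\frac1{\operatorname{vol}L_p}\int_{L_p}u\qquad(p\in R).$$
For smooth $u$, this is smooth and basic on $R$. The operator $\Pi$ is linear over basic functions. By Fubini's theorem, $\int(\Pi u)\phi=\int u\phi$ for every basic $\phi\in C_c^\infty(R)$.

We need the following case of the composite function theorem [BM]: *if $\rho:V\to\mathbb R^l$ is a proper polynomial map, then $\rho^*C^\infty(\mathbb R^l)$ is closed in $C^\infty(V)$.*

The next proposition follows [LR, MR1, MR2]. Its last assertion is Schwarz's theorem [Sch] in the case of representations.

**Proposition 5.1.**

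1. *$\Pi$ maps $B$ onto $A$ and does not raise degrees.*
2. *$\Pi$ defines a continuous $\mathcal O$-linear projection $C^\infty(V)\to\mathcal O$. In particular, $A$ is dense in $\mathcal O$.*
3. *$A$ is an integrally closed domain. It has finitely many generators $\rho=(\rho_1,\dots,\rho_l)$ with $\mathcal O=\rho^*C^\infty(\mathbb R^l)$.*

*Proof.* (1) In the notation of Lemma 3.1, for $q\in B$ and regular $t$,
$$\Pi q(p+t\xi(p))=\frac1{\operatorname{vol}L}\int_Lq(y+t\xi(y))\,dy.\tag{5}$$
The right side is a polynomial in $t$ of degree at most $\deg q$. Apply Theorem 4.1.

(2) Let $q\in B$, and let $\phi\in C_c^\infty(R)$ be basic. Since $\Delta\phi$ is basic,
$$\int(\Pi\Delta q)\phi=\int q\,\Delta\phi=\int(\Pi q)\Delta\phi=\int(\Delta\Pi q)\phi.$$
Both $\Pi\Delta q$ and $\Delta\Pi q$ are basic, so they are equal.

Thus $\sup|\Delta^j\Pi q|\le\sup|\Delta^jq|$ on every ball centred at $0$. By interior elliptic estimates, $\Pi$ is continuous on $B$ for the $C^\infty$ topology. Since $B$ is dense, $\Pi$ extends to $C^\infty(V)$. On $R$ the extension is still given by averaging.

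(3) If $a/b\in B$ with $a,b\in A$, then $b\,\Pi(a/b)=a$, so $a/b\in A$. Since $B$ is integrally closed, so is $A$.

The algebra $A$ is graded, because dilations permute the fibres. Choose homogeneous $\rho_i\in A$ of positive degree that generate the ideal $A_+B$. Include $|x|^2$ among them, so that $\rho$ is proper.

A homogeneous $a\in A_+$ can be written as $\sum q_i\rho_i$ with $\deg q_i<\deg a$. Then $a=\sum(\Pi q_i)\rho_i$. By induction on degree, the $\rho_i$ generate $A$. Finally, $\rho^*C^\infty(\mathbb R^l)$ is a closed subspace of $\mathcal O$ containing $A$, so it equals $\mathcal O$. ∎

## 6. Smooth functions

Let $\sigma:M\to X$ be any manifold submetry. Fix $L=\sigma^{-1}(x)$, a point $p\in L$, and $\varepsilon$ as in (F3). Give $C=T_xX$ the smooth structure defined by $\sigma_p$.

**Proposition 6.1.** *If $G$ is smooth on $C$, then $G\circ\hat\sigma$ is smooth on $\nu L$. The map $\exp_x$ is a diffeomorphism between the $\varepsilon$-balls in $C$ and $X$.*

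*Proof.* By Proposition 5.1, $G=g(\rho_1,\dots,\rho_l)$ for geodesic polynomials $\rho_i$. Apply Theorem A to each $\sigma_q$, $q\in L$. It shows that $\rho_i\circ\sigma_q$ is a polynomial whose degree is bounded independently of $q$. By Lemma 2.1, $\rho_i\circ\hat\sigma$ is smooth. Hence so is $G\circ\hat\sigma$.

Now let $F$ be defined on an open subset of the ball in $X$. If $F$ is smooth, then so is $F\circ\exp_x\circ\,\sigma_p=F\circ\sigma\circ\exp_p$. Conversely, suppose $F\circ\exp_x$ is smooth. Multiply it by a cutoff function and apply the first assertion. By (F3), $F\circ\sigma$ is smooth. ∎

*Proof of Theorem B.* By Proposition 6.1, $F$ is smooth near $x$ exactly when $F\circ\exp_x$ is smooth near the vertex. By a cutoff, Proposition 5.1(3) and Theorem A, this is equivalent to the stated condition. ∎

## 7. Basic forms

In Sections 7.1 and 7.2 we return to the conical setting and the notation of Section 5. Let $K$ be the fraction field of $A$.

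Since $A$ is Noetherian and integrally closed, its localizations $A_{\mathfrak p}$ at height-one primes are discrete valuation rings, and their intersection is $A$.

### 7.1 Three consequences of the basic projection

We use two theorems of Malgrange ([Ma, Chapter VI], [To, Chapter VI]). Let $T$ be a matrix of polynomials acting on $C^\infty(V)^s$.

- *The image of $T$ is closed.*
- *The kernel of $T$ is generated over $C^\infty(V)$ by polynomial vectors.*

The second statement is the flatness of smooth germs over analytic germs, hence over polynomials, combined with a partition of unity. It implies that polynomial solutions of $Tu=0$ are dense among smooth solutions.

**Lemma 7.1.** *Let $T$ be a matrix over $A$. Then $T\mathcal O^s$ is closed, and the kernel of $T$ on $\mathcal O^s$ is generated over $\mathcal O$ by its kernel on $A^s$.*

*Proof.* If $Tu$ is basic, then $Tu=T\Pi u$. So $T\mathcal O^s$ consists of the basic vectors in $TC^\infty(V)^s$, and it is closed.

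Let $u\in\mathcal O^s$ with $Tu=0$. Choose $q_i\in B^s$ with $Tq_i=0$ and $q_i\to u$. Then $\Pi q_i\in A^s$, $T\Pi q_i=0$ and $\Pi q_i\to u$. The kernel on $A^s$ is finitely generated, so its $\mathcal O$-span is closed by the first assertion. This span therefore contains $u$. ∎

**Lemma 7.2.** *Let $\mathfrak a\subset A$ be a nonzero ideal contained in no height-one prime. Then its elements have no nonconstant common divisor in $B$.*

*Proof.* Let $h$ be a common divisor. Fix $0\ne f\in\mathfrak a$ and put
$$c=\Pi\big((f/h)^2\big)/f^2\in K.$$
For $g\in\mathfrak a$, apply $\Pi$ to $g^2(f/h)^2=f^2(g/h)^2$. This gives $g^2c=\Pi((g/h)^2)\in A$. So $c\in A_{\mathfrak p}$ for every height-one prime $\mathfrak p$, and hence $c\in A$.

Positivity of averaging gives $c\ne0$. Therefore
$$2\deg f\le\deg\Pi\big((f/h)^2\big)\le2\deg f-2\deg h,$$
and $h$ is constant. ∎

**Lemma 7.3.** *Let $0\ne f\in A$ and $q\in B$. If $f$ divides a power of $q$ in $B$, then $f$ divides a power of $\Pi q$ in $A$.*

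*Proof.* We may assume $d=\deg f>0$. Put $W=R\cap\{f\ne0\}$, and consider a line $\gamma(t)=p+t\xi(p)$ with $p\in W$. Identity (5) and the identities $f(y+t\xi(y))=f(\gamma(t))$, for $y\in L_p$, are polynomial in $t$. So they hold for complex $t$.

Every complex root of $f\circ\gamma$ is thus a root of each $q(y+t\xi(y))$, and hence of $(\Pi q)\circ\gamma$. It follows that the basic function $(\Pi q)^d/f$ is a polynomial of bounded degree along every $W$-line. By Theorem 4.1, it belongs to $A$. ∎

### 7.2 Forms on the cone

Since $A$ is dense in $\mathcal O$, the differentials of its elements span the cotangent space at each point of $C_{\rm reg}$. By the Jacobian criterion, $K$ has transcendence degree $m$. Fix $a_1,\dots,a_m\in A$ with generically independent differentials.

Theorem C is trivial for $k=0$ and $k>m$, so fix $1\le k\le m$. The space $\Omega_K^k$ of rational $k$-forms has the $K$-basis $da_I=da_{i_1}\wedge\dots\wedge da_{i_k}$. Its elements are $k$-forms on open dense subsets of $C_{\rm reg}$. The elements of its $K$-dual are $k$-vector fields on such subsets.

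Let $N$ be a finitely generated $A$-submodule that spans one of these two $K$-spaces. Write $N^*$ for the set of elements of the other space that pair with $N$ into $A$. It is again finitely generated and spanning.

**Lemma 7.4.** *Let $\theta$ be a tensor field on $C$ of the type dual to $N$. If $\theta$ pairs with every element of $N$ into $\mathcal O$, then $\theta\in\mathcal O N^*$.*

*Proof.* Let $n_1,\dots,n_s$ generate $N$, and let the rows of a matrix $T$ generate their relations over $A$. Evaluation on the $n_i$ identifies $N^*$ with the kernel of $T$ on $A^s$.

The vector $(\theta(n_i))_i$ lies in the kernel of $T$ on $\mathcal O^s$. By Lemma 7.1, some element of $\mathcal ON^*$ has the same pairings with the $n_i$. It equals $\theta$, because the $n_i$ span pointwise on an open dense set. ∎

Let $\mathcal D\subset\Omega_K^k$ be the $A$-module generated by the forms $db_1\wedge\dots\wedge db_k$ with $b_i\in A$. It is generated by the finitely many forms $d\rho_I$.

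**Proposition 7.5.** *If $\omega$ is a basic $k$-form on $C$ and $\Xi\in\mathcal D^*$, then $\omega(\Xi)\in\mathcal O$.*

*Proof.* The Gram matrix $\Gamma=(\langle da_I,da_J\rangle)$ has entries in $A$ and nonzero determinant $\delta$. Call a smooth form $\eta$ on $V$ *horizontal* if its contraction with every vector tangent to a regular fibre vanishes. This is equivalent to
$$\delta\eta=\sum_{I,J}(\operatorname{adj}\Gamma)_{IJ}\,\langle\eta,da_J\rangle\,da_I,\tag{6}$$
which is a linear system with polynomial coefficients. For horizontal $\eta$ put
$$\ell(\eta)=\sum_{I,J}(\operatorname{adj}\Gamma)_{IJ}\,\langle\eta,da_J\rangle\,\Xi(da_I)=\delta\,\eta(\Xi).$$

*Claim.* If $\eta$ is horizontal and has polynomial coefficients, then $\Pi\ell(\eta)\in\delta A$.

The claim implies the proposition. By Malgrange's theorem applied to (6), $\sigma^*\omega$ is a $C^\infty$-limit of horizontal polynomial forms $\eta_i$. The smooth function $\ell(\sigma^*\omega)=\delta\,\omega(\Xi)$ is basic, so it is the limit of the functions $\Pi\ell(\eta_i)\in\delta A$. By Lemma 7.1, it lies in $\delta\mathcal O$.

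To prove the claim, extend $\Pi$ $K$-linearly to $KB=(A\setminus0)^{-1}B$. It suffices to show that $\Pi(\eta(\Xi))\in A_{\mathfrak p}$ for each height-one prime $\mathfrak p$.

Choose $\tau\in A$ generating $\mathfrak pA_{\mathfrak p}$. Choose $y_2,\dots,y_m\in A$ whose residues modulo $\mathfrak p$ are algebraically independent. Then $\tau,y_2,\dots,y_m$ is a transcendence basis of $K$. Put $B_{\mathfrak p}=(A\setminus\mathfrak p)^{-1}B$. This is a unique factorization domain, and $KB=B_{\mathfrak p}[1/\tau]$. By (6),
$$\eta=\frac{d\tau}{\tau}\wedge\sum_{|I|=k-1}u_I\,dy_I+\sum_{|J|=k}w_J\,dy_J,\qquad u_I,w_J\in B_{\mathfrak p}[1/\tau],\tag{7}$$
where $I,J\subset\{2,\dots,m\}$.

Let $h\in B$ be an irreducible factor of $\tau$ that is not a unit in $B_{\mathfrak p}$. Then $hB\cap A$ is a nonzero prime contained in $\mathfrak p$, so it equals $\mathfrak p$. Thus $y_2,\dots,y_m$ remain algebraically independent modulo $h$. Extend them to elements $y_2,\dots,y_n\in B$ that are algebraically independent modulo $h$.

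Let $\Lambda=B_{(h)}$. By the conormal sequence and Nakayama's lemma, $dh,dy_2,\dots,dy_n$ is a basis of the free module of $1$-forms with coefficients in $\Lambda$. Write $\tau$ as a unit of $\Lambda$ times $h^e$, with $e\ge1$. Then
$$\frac{d\tau}\tau=\Big(\frac eh+\alpha_1\Big)dh+\sum_{i=2}^n\alpha_i\,dy_i,\qquad\alpha_i\in\Lambda.$$

The coefficient of $dh\wedge dy_I$ in $\eta$ is $(e/h+\alpha_1)u_I$. It lies in $\Lambda$ because $\eta$ is polynomial. Hence $u_I\in h\Lambda$. The first term of (7) therefore has coefficients in $\Lambda$, and it follows that $w_J\in\Lambda$.

This holds for every such $h$. So $u_I,w_J\in B_{\mathfrak p}$, and $\tau$ divides a power of each $u_I$ in $B_{\mathfrak p}$. Clear denominators from $A\setminus\mathfrak p$ and apply Lemma 7.3. A power of $\Pi u_I$ then lies in the prime ideal $\tau A_{\mathfrak p}$, so $\Pi u_I\in\tau A_{\mathfrak p}$. Consequently
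$$\Pi(\eta(\Xi))=\sum_I\frac{\Pi u_I}{\tau}\,\Xi(d\tau\wedge dy_I)+\sum_J(\Pi w_J)\,\Xi(dy_J)\in A_{\mathfrak p}.$$
This proves the claim. ∎

### 7.3 Proof of Theorem C

Return to the setting of Section 6, with $L=\sigma^{-1}(x)$ and $C=T_xX$. By Theorem A, all the submetries $\sigma_q$, $q\in L$, define the same algebra $A$ on $C$. By Proposition 6.1, $\hat\sigma$ is a smooth map over $C_{\rm reg}$. Write $\hat f=f\circ\hat\sigma$.

**Lemma 7.6.** *For $\beta\in\mathcal D^{**}$, the form $\hat\sigma^*\beta$ extends smoothly to $\nu L$.*

*Proof.* At a height-one prime $\mathfrak p$, the module $\mathcal D_{\mathfrak p}$ is finitely generated and torsion-free over a discrete valuation ring. So it is free, and $(\mathcal D^{**})_{\mathfrak p}=\mathcal D_{\mathfrak p}$. Hence the nonzero ideal
$$\mathfrak a=\{f\in A:f\beta\in\mathcal D\}$$
lies in no height-one prime.

For $f\in\mathfrak a$, the form $\hat f\,\hat\sigma^*\beta$ is a finite sum of forms $\hat b_0\,d\hat b_1\wedge\dots\wedge d\hat b_k$ with $b_i\in A$. So it extends to a smooth form $\theta_f$ on $\nu L$. In local vector bundle coordinates, the coefficients of $\theta_f$ are polynomials of bounded degree in the fibre variable. By density, $\hat g\,\theta_f=\hat f\,\theta_g$ for $f,g\in\mathfrak a$.

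Fix $0\ne f\in\mathfrak a$. On each $\nu_q$, every coefficient of $\theta_f/\hat f$ is a rational function whose reduced denominator divides $g\circ\sigma_q$ for all $g\in\mathfrak a$. By Lemma 7.2 for $\sigma_q$, it is a polynomial. Its degree is bounded independently of $q$.

These coefficients are smooth on the open set $\{\hat f\ne0\}$, which meets every $\nu_q$. Interpolation at points of this set shows that the polynomials depend smoothly on $q$. ∎

*Proof of Theorem C.* The statement is local. By Proposition 6.1, we may use $\exp_x$ to identify smooth functions and $k$-derivations near $x$ with those near the vertex of $C$. After multiplying by a cutoff, we regard $\omega$ as a form on $C$ supported in the $\varepsilon$-ball.

Suppose $\omega$ is basic for $\sigma$. Restricting $\sigma^*\omega$ to the slice through $p$ shows that $\omega$ is basic for $\sigma_p$. Let $\Xi$ be a locally defined $k$-derivation, and let $\chi$ be a cutoff supported in its domain. Lemma 7.4 with $N=\mathcal D$ gives $\chi\Xi\in\mathcal O\mathcal D^*$. By Proposition 7.5, $\chi\,\omega(\Xi)$ is smooth. Hence $\omega(\Xi)$ is smooth.

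Conversely, suppose $\omega$ pairs smoothly with all $k$-derivations. By Proposition 5.1(3) and the chain rule, every element of $\mathcal D^*$ is a $k$-derivation. Lemma 7.4 with $N=\mathcal D^*$ gives
$$\omega=\sum_ig_i\beta_i,\qquad g_i\in\mathcal O,\quad\beta_i\in\mathcal D^{**}.$$
By Proposition 6.1 and Lemma 7.6, $\hat\sigma^*\omega$ extends smoothly to $\nu L$. By (F3), $\sigma^*\omega$ extends smoothly to the tube about $L$. By continuity, the extension is a pullback over the whole regular part of the tube. So $\omega$ is basic. ∎

This completes the proof of the Main Theorem.

**Remark.** For proper isometric actions, completeness of $M$ is unnecessary. Sections 6 and 7.3 take place in one tube about an orbit, where the slice theorem supplies (F1), (F3) and the structure of the regular part.
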